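\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Subsampled Fourier Matrices in Every Characteristic]{Lower and Upper Bounds for the Restricted Isometry Property of Subsampled Fourier Matrices in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

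\begin{abstract}
Let $M$ consist of random rows of the Fourier matrix of $\F_p^n$, and let $N=p^n$.
For every prime $p$ and every $2\le k\le N$, we show that $\Omega(\eps^{-2}k(\log N+\log k\log(N/k)/\log p))$ rows are needed for $M$ to preserve the squared norms of all $k$-sparse vectors up to a factor $1\pm\eps$, where $\eps<1/8$.
We prove a matching upper bound whenever $k/\eps\le\exp((\log N)^{1/5})$, so in this range the number of rows is determined up to a universal constant as a function of $k$, $N$, $p$ and $\eps$.
The upper bound applies to all finite abelian groups.
In the same range it shows that $O(\eps^{-2}k\log N)$ rows of the ordinary discrete Fourier transform suffice, which is the conjectured order in $k$ and $N$.
\end{abstract}
\maketitle

\section{Introduction}

A vector is $k$-sparse if at most $k$ of its entries are non-zero.
Following Cand\`es and Tao~\cite{CT05}, a matrix $M\in\C^{q\times N}$ has the $(k,\eps)$-restricted isometry property if
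\[
\bigl|\|Mv\|_2^2-\|v\|_2^2\bigr|\le\eps\|v\|_2^2
\]
for every $k$-sparse $v\in\C^N$.
This property is the standard sufficient condition for stable recovery of sparse signals.
Throughout this paper, $M$ is obtained by drawing $q$ rows uniformly and independently from the character table of an abelian group $G$ of order $N$, and dividing by $\sqrt q$.
The question is how large $q$ has to be.
The main examples are $G=\Z_N$, which gives the discrete Fourier transform, and $G=\F_p^n$, which gives the Walsh--Hadamard matrix when $p=2$.

For fixed $\eps$, a sequence of works~\cite{CT06,RV08,CGV13,B14,HR17} led to the upper bound $O(k\log^2k\log N)$.
Burstein, Iosevich and Krause~\cite{BIK26} recently improved it to $O(\eps^{-5}k\log(2k/\eps)\log(2eN/k))$, for rows sampled without replacement.
They remark that $\eps^{-5}$ can be lowered to $\eps^{-2}\log(2/\eps)$, and leave the sharp dependence on $\eps$ open.
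None of these bounds depends on the structure of $G$.
For $G=\Z_N$ it is conjectured that $O(k\log N)$ rows are enough (see~\cite{RV08} and the introduction of~\cite{BLLMR23}).

As for lower bounds, Bandeira, Lewis and Mixon~\cite{BLM18} obtained $\Omega(k\log N)$ from a coupon collector argument.
For $G=\F_p^n$ and $\Omega(\log^2N)\le k\le N^{1/3}$, Rao~\cite{R19} showed that the property fails with constant probability unless $q=\Omega(k\log k\log N/\log p)$.
B{\l}asiok, Lopatto, Luh, Marcinek and Rao~\cite{BLLMR23} proved the bound $\Omega(k\log k\log(N/k))$, with failure probability tending to one, for $p=2$ and $\min(k,N/k)\ge(\log_2N)^{12}$.
They note that their proof extends to other primes with a loss of $\log p$.
Our first result removes the restrictions on $k$ and gains a factor $\eps^{-2}$.

\begin{theorem}\label{thm:lower}
There are universal constants $c,C>0$ with the following property.
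Let $G=\F_p^n$, $N=p^n$, $2\le k\le N$ and $0<\eps<\min(1,k/16)$, and put
\[
\Lambda=\log N+\frac{\log k\,\log(N/k)}{\log p}.
\]
If $q\le c\eps^{-2}k\Lambda$, then with probability at least $1-Ce^{-c\sqrt{\log N}}$ the matrix $M$ does not have the $(k,\eps)$-restricted isometry property.
If $k$ is a power of $p$ and $q\le ck\Lambda$, then with probability at least $1-CN^{-1/4}$ the kernel of $M$ contains a non-zero $k$-sparse vector.
\end{theorem}

Since the known upper bounds do not involve $p$, one might hope to remove the division by $\log p$.
Our second result shows that this is impossible.

\begin{theorem}\label{thm:upper}
There is a universal constant $C$ with the following property.
Let $G$ be a product of $n$ cyclic groups, $N=|G|$, $2\le k\le N$ and $0<\eps<1$. If
\[
q\ge C\eps^{-2}k\bigl(\log N+n\log k+\log^5(k/\eps)\bigr),
\]
then $M$ has the $(k,\eps)$-restricted isometry property with probability at least $1-1/N$.
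\end{theorem}

For $G=\F_p^n$ we have $n\log k=\log k\log N/\log p$, so the two theorems combine as follows.

\begin{corollary}\label{cor:tight}
Let $k\ge2$, $0<\eps<1/8$ and $k/\eps\le\exp((\log N)^{1/5})$.
For $G=\F_p^n$, the number of rows needed for the $(k,\eps)$-restricted isometry property to hold with high probability is
\[
\Theta\left(\eps^{-2}k\log N\left(1+\frac{\log k}{\log p}\right)\right),
\]
with universal implied constants.
For $G=\Z_N$, with $N$ prime or not, $O(\eps^{-2}k\log N)$ rows suffice.
\end{corollary}

To our knowledge, the bound $O(k\log N)$ was not previously known in any range where $k$ is unbounded and $k=o(N)$.
We do not settle the conjecture for all $k$; see Remark~\ref{rem:open}.
A more technical form of Theorem~\ref{thm:upper} is stated in Section~\ref{sec:upper}.

To prove Theorem~\ref{thm:lower}, we bias the distribution of the rows so that a hidden sparse vector is distorted, and show that the bias cannot be detected.
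Theorem~\ref{thm:upper} rests on a link between moments and additive structure.
Every Freiman homomorphism of a set of frequencies acts on the functions that maximize the $L^{2r}$ norm among unit vectors with those frequencies.
We show that when the maximum is large, the maximizers have small metric entropy, and so there are few homomorphisms.
Hence the sets of frequencies that support highly concentrated functions are cheap to describe, which makes a union bound over them affordable.

\subsection{Related Work}

The second moment calculation in Section~\ref{sec:lower} builds on the calculations over subspaces in~\cite{R19,BLLMR23}.
Those papers look for vectors in the kernel.
We apply the second moment method to a likelihood ratio, as is standard for planted problems, and this lets us treat small $\eps$ and values of $k$ far from a power of $p$.

Counting sets through their Freiman homomorphisms is an idea of Green~\cite{G05}, who used it to show that the clique numbers of random Cayley graphs on $\Z_N$ and $\F_2^n$ have different orders.
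Conlon, Fox, Pham and Yepremyan~\cite{CFPY24} bound the Freiman dimension of a set $B\subseteq\F_p^n$ with $|B-B|\le K|B|$ by $K+\log_p|B|$.
Claim~\ref{claim:moments} below is an analogue in which a large moment replaces small doubling.

Several other ingredients of Section~\ref{sec:upper} are adapted from earlier work.
Claim~\ref{claim:rudin} is a form of Rudin's inequality~\cite{Ru60}.
Claim~\ref{claim:chain} uses Bourgain's device of removing dissociated sets one at a time~\cite{B90}, and a proportionality condition of the kind studied by Pisier~\cite{P83}.
Claim~\ref{claim:large} is close in spirit to a theorem of Talagrand~\cite{T95}, and its proof combines the relative entropy potential used in~\cite{BIK26} with a sample compression argument~\cite{LW86}.
The final chaining uses Maurey's empirical method outside a small exceptional set, as in Haviv and Regev~\cite{HR17}.

\section{Notation}

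Logarithms are natural unless a base is shown, and $y_+=\max(y,0)$.
The letters $c$ and $C$ denote positive universal constants that may change from line to line.

Let $G=\Z_{N_1}\times\cdots\times\Z_{N_n}$ with all $N_j\ge2$, and let $\chi_a(x)=\exp(2\pi\mathrm{i}\sum_ja_jx_j/N_j)$ for $a,x\in G$.
The sample is $Q=(x_1,\ldots,x_q)$, and $M_{i,a}=\chi_a(x_i)/\sqrt q$.
For a function $f$ on $G$ we write
\[
\int f=\frac1N\sum_{x\in G}f(x),\qquad \int_Qf=\frac1q\sum_{i=1}^qf(x_i),\qquad f=\sum_{a\in G}\hat f(a)\chi_a .
\]
Norms $\|f\|_r$, inner products and measures of sets refer to $\int$, while $\|\hat f\|_1=\sum_a|\hat f(a)|$.
A \emph{unit} function has $\|f\|_2=1$.
Let $H_S$ be the span of $\{\chi_a:a\in S\}$, and call $f$ \emph{$k$-sparse} if $f\in H_S$ with $|S|\le k$.
Such an $f$ satisfies $\|f\|_\infty\le\|\hat f\|_1\le\sqrt k\|f\|_2$.
The \emph{part of $f$ on $B$} is its orthogonal projection onto $H_B$.
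In this language, the restricted isometry property says that $|\int_Q|f|^2-1|\le\eps$ for all $k$-sparse unit $f$.

Besides the inequalities of Chernoff and Hoeffding, we use two standard facts.
The first is Sudakov's inequality~\cite[Chapter 3]{LT91}: if $Z$ is a standard Gaussian vector in a Euclidean space and $u_1,\ldots,u_m$ have pairwise distances at least $\delta$, then $\delta\sqrt{\log m}\le C\,\E\max_j\langle Z,u_j\rangle$.
The second concerns relative entropy~\cite{Cs75}: if $\nu'$ is a distribution of full support on a finite set and $\mathcal K$ is a non-empty closed convex set of distributions, then $\KL(\cdot\|\nu')$ has a unique minimizer $\nu''$ on $\mathcal K$, and
\begin{equation}\label{eq:pyth}
\KL(\nu\|\nu'')\le\KL(\nu\|\nu')\qquad\text{for all }\nu\in\mathcal K.
\end{equation}

The remaining definitions are needed only in Section~\ref{sec:upper}. They depend on the parameters
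\[
\ell=\lceil5\log q\rceil,\qquad w=8\ell .
\]

\begin{definition}
A set $I\subseteq G$ is \emph{independent over} $B\subseteq G$ if no sum $\pm a_1\pm\cdots\pm a_t$ of distinct elements of $I$, with $1\le t\le w$, lies in $(B-B)\cup\{0\}$.
It is \emph{independent} if it is independent over $\emptyset$.
We write $\dim B$ for the largest size of an independent subset of $B$.
\end{definition}

\begin{definition}
A map $\psi$ from $B\subseteq G$ to an abelian group is a \emph{homomorphism} if $\sum_{a\in B}m_a\psi(a)=0$ whenever the integers $m_a$ satisfy $\sum_{a\in B}m_aa=0$ and $\sum_{a\in B}|m_a|\le w+2$.
We write $\rho(B)$ for the logarithm of the number of homomorphisms from $B$ to $G$.
\end{definition}

Restrictions of homomorphisms are homomorphisms, so $\rho(B\cup D)\le\rho(B)+\rho(D)$.
Also $0\le\rho(D)\le|D|\log N$.

\begin{definition}
For a non-empty set $S\subseteq G$ and a function $u$ on $G$, let
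\[
\|u\|_S=\max\left\{r^{-1/2}\Bigl(\int|g|^2|u|^{2r}\Bigr)^{1/(2r)}\ :\ r\in\{1,\ldots,\ell\},\ g\in H_S,\ \|g\|_2=1\right\}.
\]
\end{definition}

This is a norm, it depends only on $|u|$, and $\|u\|_S\le\|u\|_\infty$.
Taking $g$ to be a character gives $\|u\|_{2r}\le\sqrt r\|u\|_S$ for $r\le\ell$.

\section{Proof of Lower Bound}\label{sec:lower}

In this section $G=\F_p^n$.
Let $d=\lfloor\log_pk\rfloor$ and $t=\lfloor k/p^d\rfloor$, and put
\[
S=\F_p^d\times\{0,\ldots,t-1\}\times\{0\}^{n-d-1},\qquad s=|S|=tp^d,\qquad h=\frac1{s^2}\Bigl|\sum_{a\in S}\chi_a\Bigr|^2,
\]
where $S=G$ if $k=N$.
Then $\max(2,k/2)\le s\le k$, $0\le h\le1$ and $\int h=1/s$.
The equation $a+b=a'+b'$ has at least $p^{3d}(2t^3+t)/3$ solutions in $S$, so $\int h^2\ge2/(3s)$.
Hence the variance $V=\int h^2-1/s^2$ satisfies
\begin{equation}\label{eq:var}
\frac1{6s}\le V\le\frac1s .
\end{equation}
For every invertible affine map $\alpha$ of $G$, the function $f_\alpha=s^{-1/2}\sum_{a\in S}\chi_a\circ\alpha$ is a $k$-sparse unit function, and $|f_\alpha|^2=s\cdot h\circ\alpha$.

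Let $-s/(s-1)\le\theta\le s$.
The \emph{$\theta$-planted} distribution of $Q$ is obtained by choosing $\alpha$ uniformly and then drawing $x_1,\ldots,x_q$ independently with density $1+\theta(h\circ\alpha-1/s)$.
We first show that it is close to the uniform distribution.

\begin{claim}\label{claim:planted}
If $q\theta^2\le s\Lambda/400$, then the total variation distance between the $\theta$-planted distribution and the uniform distribution on $G^q$ is at most $CN^{-1/4}$.
\end{claim}

\begin{proof}
Let $Y$ be the density of the planted distribution with respect to the uniform one.
Put $\lambda=q\theta^2/s$ and $R=s\int(h-1/s)(h\circ\alpha-1/s)$.
The invertible affine maps form a group, so for uniform $Q$,
\[
\E Y^2=\E_\alpha(1+\theta^2R/s)^q\le\E_\alpha e^{\lambda R}.
\]
Here $1+\theta^2R/s\ge0$, since it is the inner product of two densities.
By Cauchy--Schwarz, it is enough to prove $\E e^{\lambda R}\le1+CN^{-1/2}$.

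Write $\alpha(x)=Bx+z$, so that
\begin{equation}\label{eq:R}
R=s\sum_{y\ne0}\hat h(y)\,\overline{\hat h(B^{\mathsf T}y)}\,\chi_y(z).
\end{equation}
For $y\neq0$, the vector $B^{\mathsf T}y$ is uniform on $G\setminus\{0\}$.
Averaging over $z$ and then over $B$ gives $\E R=0$ and $\E R^2=s^2V^2/(N-1)\le1/(N-1)$.
Also $R\le sV\le1$.

Let $m=\min(d,n-d)$ and $u=100/(m+2)$.
Since $\Lambda\le\log N+(d+1)(n-d)\log p\le(m+2)\log N$, we have $\lambda u\le\frac14\log N$ and $\lambda\le C\log^2N$.
We bound $e^y-1-y$ by $y^2e^{y_+}$ for $y\le\lambda u$, and by $e^y$ for $y>\lambda u$. This gives
\begin{equation}\label{eq:split}
\E e^{\lambda R}\le1+\frac{\lambda^2N^{1/4}}{N-1}+N^{(m+2)/400}\Pr[R>u].
\end{equation}
The middle term is at most $CN^{-1/2}$.
The last term vanishes unless $u<1$, so assume $m\ge99$.

The function $\hat h$ is bounded by $1/s$ and supported on $W=\F_p^{d+1}\times\{0\}^{n-d-1}$.
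By~\eqref{eq:R}, $R\le|W\cap W'|/s$, where $W'=(B^{\mathsf T})^{-1}W$ is a uniformly random subspace of dimension $d+1$.
Thus $R>u$ implies $|W\cap W'|>p^d/m$, and then $W\cap W'$ has dimension at least $j=d-\lfloor m/8\rfloor$.
There are at most $4p^{j(d+1-j)}$ subspaces of $W$ of dimension $j$, and each lies in $W'$ with probability at most $p^{-j(n-d-1)}$. Therefore
\[
\Pr[R>u]\le4p^{-j(n-d-2-\lfloor m/8\rfloor)}\le4p^{-d(n-d)/2}\le4N^{-m/4},
\]
and the last term of~\eqref{eq:split} is at most $4/N$.
\end{proof}

It remains to check that the planted vector is distorted.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We begin with the second assertion.
If $k$ is a power of $p$, then $s=k$ and $h$ takes only the values $0$ and $1$.
For $\theta=-s/(s-1)$ the planted density vanishes wherever $f_\alpha\ne0$, so $f_\alpha$ vanishes on every planted sample.
As $\theta^2\le4$, Claim~\ref{claim:planted} applies when $q\le k\Lambda/1600$.

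For the first assertion, two cases are deterministic.
If $q<k$, then $M$ has a non-zero $k$-sparse vector in its kernel.
If $3\cdot6^q\le N$, cut the unit circle into six equal arcs.
By the pigeonhole principle there are $k_0=\min(k,3)$ characters whose values at each $x_i$ lie in a common arc.
Their normalized sum $f$ has $\int_Q|f|^2\ge3k_0/4>1+\eps$.

So assume $q\ge k$ and $3\cdot6^q>N$, and let $\theta=\min(s,\sqrt{s\Lambda/(400q)})$.
If $c$ is small enough, the hypotheses give $\theta\ge8\eps$.
In the planted distribution, given $\alpha$, the variables $h(\alpha(x_i))\in[0,1]$ are independent with mean $1/s+\theta V$.
By~\eqref{eq:var} this mean lies between $(1+\theta/6)/s$ and $(1+\theta)/s$.
The Chernoff bound gives
\[
\Pr\left[\int_Q|f_\alpha|^2\le1+\frac\theta8\right]\le\exp\left(-\frac{cq\theta^2}{s(1+\theta)}\right).
\]
If $\theta=s$, this is at most $e^{-cq}\le CN^{-c}$.
Otherwise $q\theta^2/s=\Lambda/400$ and $\theta\le\sqrt\Lambda$, so it is at most $e^{-c\sqrt{\log N}}$.
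Claim~\ref{claim:planted} transfers the failure of the restricted isometry property to the uniform distribution.
\end{proof}

\section{Proof of Upper Bound}\label{sec:upper}

Now $G$ is any product of $n$ cyclic groups, $2\le k\le N$ and $q\ge k$. Put
\[
\Gamma=\log N+n\log k,\qquad T=k(\Gamma+\ell^5).
\]
We prove the following form of Theorem~\ref{thm:upper}.

\begin{theorem}\label{thm:tech}
There is a universal constant $C_0$ such that if $q\ge C_0^2T$, then $M$ has the $(k,C_0\sqrt{T/q})$-restricted isometry property with probability at least $1-1/N$.
\end{theorem}

To deduce Theorem~\ref{thm:upper}, write $q=tk/\eps^2$.
Then $\ell^5\le C(\log^5(k/\eps)+\log^5t)$.
If $t$ is at least a large enough multiple of $\Gamma+\log^5(k/\eps)$, it follows that $t\ge C_0^2(\Gamma+\ell^5)$, which says that $C_0\sqrt{T/q}\le\eps$.

The first five claims concern sets of frequencies and do not involve the sample.
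We begin with the moments of functions on an independent set.

\begin{claim}\label{claim:rudin}
Let $I$ be independent over $B$, and let $g$ be either a unit function in $H_B$ or the constant $1$.
For $u\in H_I$ and integers $1\le r\le w/2$,
\[
\Bigl(\int|g|^2|u|^{2r}\Bigr)^{1/(2r)}\le2\sqrt r\,\|u\|_2 .
\]
\end{claim}

\begin{proof}
Write $\Re u=\sum_{a\in I}|\hat u(a)|\xi_a$, where $\xi_a=\Re(\zeta_a\chi_a)$ and $|\zeta_a|=1$.
Draw $x$ with density $|g|^2$.
The Fourier coefficients of $|g|^2$ vanish outside $(B-B)\cup\{0\}$, so any product of between $1$ and $w$ of the $\xi_a(x)$, with distinct indices, has mean zero.
Given $x$, draw independent signs $\sigma_a$ with means $\xi_a(x)$.
Unconditionally, these signs are uniform and $w$-wise independent.
By Jensen's inequality,
\[
\E(\Re u(x))^{2r}\le\E\Bigl(\sum_a|\hat u(a)|\sigma_a\Bigr)^{2r}\le(2r-1)!!\,\|u\|_2^{2r}\le r^r\|u\|_2^{2r}.
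\]
The same bound holds for $\Im u$.
\end{proof}

The next claim is the main step. It says that a large moment has few maximizers.

\begin{claim}\label{claim:max}
Let $D\subseteq G$ have size $s\ge1$, and let $r\ge2$ be an integer.
Define $\Theta>0$ so that $\Theta^{r-1}$ is the maximum of $\int|f|^{2r}$ over unit $f\in H_D$.
Suppose that $\|f\|_{4r}^2\le\Theta$ for all unit $f\in H_D$.
Then for $0<\eta\le1$, any set of maximizers with pairwise $L^2$ distances at least $\eta$ has size at most
\[
\exp\left(C\,\frac{rs}{\Theta}\log\frac{2s}\eta\right).
\]
\end{claim}

\begin{proof}
Since $|f|^2\le s$ for unit $f\in H_D$, we have $\Theta\le s$. Thus $K=rs/\Theta$ is at least $2$.
Let $P$ be the orthogonal projection onto $H_D$, and let $\phi(z)=|z|^{2r-2}z/\Theta^{r-1}$.
Every maximizer $f$ satisfies
\begin{equation}\label{eq:maxfacts}
P\phi(f)=f,\qquad\int|f|^{2r-2}\le\Theta^{r-2},\qquad\|\phi(f)\|_1\le\Theta^{-1/2},\qquad\|\phi(f)\|_2\le\sqrt s .
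\end{equation}
The first is the Lagrange condition.
The second is H\"older's inequality for the density $|f|^2$, and the third follows from it by Cauchy--Schwarz.
The fourth holds because $\|f\|_{4r-2}^{2r-1}\le\Theta^{r-1/2}$.

Fix a maximizer $f_0$ and a radius $\delta\in[\eta/2,2]$.
For a maximizer $f$ with $\|f-f_0\|_2\le\delta$, put
\[
h=\phi(f)-\phi(f_0),\qquad b=\Re\bigl(h\,\overline{(f-f_0)}\bigr),\qquad m=\max(|f|,|f_0|).
\]
Then $Ph=f-f_0$, and so $\int b=\|f-f_0\|_2^2\le\delta^2$.
On $\C=\R^2$, the map $\phi$ is the gradient of a convex function whose Hessian at $z$ has norm at most $2r(|z|^2/\Theta)^{r-1}$.
Integrating the Hessian along the segment from $f_0(x)$ to $f(x)$ shows that $h(x)$ is the image of $f(x)-f_0(x)$ under a positive semidefinite matrix of norm at most $2r(m(x)^2/\Theta)^{r-1}$.
Hence, pointwise,
\begin{equation}\label{eq:coco}
b\ge0\qquad\text{and}\qquad|h|^2\le2r(m^2/\Theta)^{r-1}\,b .
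\end{equation}

Write $h=h_0+h_1+h_2$ according to the following partition of $G$.
The term $h_0$ lives on the set where $m^2\le\Theta/256$.
There $|h|^2\le b/64$ by~\eqref{eq:coco}, so $\|h_0\|_2\le\delta/8$.
The term $h_1$ lives on the remaining points with $|f|\le(1+1/r)|f_0|$.
By~\eqref{eq:coco} and~\eqref{eq:maxfacts},
\begin{equation}\label{eq:h1}
|h_1|^2\le Wb,\qquad\text{where }W=2e^2r(|f_0|^2/\Theta)^{r-1}\text{ and }\int W\le2e^2r/\Theta .
\end{equation}
The term $h_2$ lives on the rest, where $|f|>(1+1/r)|f_0|$ and $|f|>\sqrt\Theta/16$.
There $|\phi(f_0)|\le|\phi(f)|/2$, so $|h|\le2|\phi(f)|$ and
\[
b\ge\bigl(|\phi(f)|-|\phi(f_0)|\bigr)\bigl(|f|-|f_0|\bigr)\ge\frac{|\phi(f)|\,|f|}{2(r+1)}\ge\frac{c\sqrt\Theta}{r}|h| .
\]
Together with~\eqref{eq:maxfacts}, this gives
\begin{equation}\label{eq:h2}
\|h_2\|_1\le C\Theta^{-1/2}\min(1,r\delta^2),\qquad\|h_2\|_2\le2\sqrt s .
\end{equation}

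Let $Z=\sum_{a\in D}\gamma_a\chi_a$, where the real and imaginary parts of the $\gamma_a$ are independent standard Gaussians.
This is a standard Gaussian vector in $H_D$, viewed as a real space.
For every $x$ we have $\Pr[|Z(x)|>y]=e^{-y^2/(2s)}$.
So $\E|Z(x)|^2=2s$, and with $\tau=2\sqrt{s\log(2s/\eta)}$ we have $\E(|Z(x)|-\tau)_+^2\le\eta^2/(2s)$.
Since $PZ=Z$, the bounds~\eqref{eq:h1} and~\eqref{eq:h2} give
\[
|\langle Z,P(h_1+h_2)\rangle|\le\delta\Bigl(\int W|Z|^2\Bigr)^{1/2}+C\tau\Theta^{-1/2}\min(1,r\delta^2)+2\sqrt s\,\bigl\|(|Z|-\tau)_+\bigr\|_2 .
\]
The right side does not depend on $f$.
With $\beta_\delta=\min(r\delta^2,1/(r\delta^2))$, its expectation is at most
\[
C\delta\sqrt K+C\delta\sqrt{K\beta_\delta\log(2s/\eta)}+\sqrt2\,\eta .
\]
Now $P(h_1+h_2)$ is within $\delta/8$ of $f-f_0$, so maximizers at distance at least $\delta/2$ from each other give vectors $P(h_1+h_2)$ at distance at least $\delta/4$.
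Apply Sudakov's inequality to a maximal $\delta/2$-separated set, and recall that $\eta\le2\delta$.
We find that the maximizers within $\delta$ of $f_0$ are covered by at most $\exp(CK(1+\beta_\delta\log(2s/\eta)))$ balls of radius $\delta/2$ centered at maximizers.

Use this for $\delta=2,1,1/2,\ldots$ until the radius drops below $\eta/2$.
There are at most $C\log(2/\eta)$ steps, and $\sum_\delta\beta_\delta\le C$.
So all maximizers are covered by $\exp(CK\log(2s/\eta))$ balls, each containing at most one point of the given set.
\end{proof}

We now let homomorphisms act on the maximizers.
The first hypothesis below already implies $\int|u|^{2r}\le(8rL)^r$.
The point of the claim is to lower the exponent to $r-1$.

\begin{claim}\label{claim:moments}
Let $U\subseteq G$ with $1\le|U|\le k$, let $L\ge1$, and let $2\le r\le\ell+1$ be an integer.
Suppose that $\|u\|_{4r}^2\le8rL$ for all unit $u\in H_U$, and that $\rho(D)\ge\Gamma|D|/L$ for all $D\subseteq U$.
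Then $\int|u|^{2r}\le(CrL)^{r-1}$ for all unit $u\in H_U$.
\end{claim}

\begin{proof}
Let $m(D)$ be the maximum of $\int|f|^{2r}$ over $f\in H_D$ with $\|f\|_2\le1$.
Choose $D\subseteq U$ to maximize $m(D)e^{-|D|/k}$.
Then $D\ne\emptyset$, and we write $m(D)=\Theta^{r-1}$.
Since $m(U)\le e\,m(D)\le(e\Theta)^{r-1}$, it is enough to show $\Theta\le CrL$.
We may assume $\Theta\ge8rL$.
Then Claim~\ref{claim:max} applies to $D$, and $r\le\Theta\le k$.

Let $f$ be a maximizer for $D$, and let $a\in D$.
As $\|f\|_{2r}\ge1$, we have $\|f-\hat f(a)\chi_a\|_{2r}\ge(1-|\hat f(a)|)\|f\|_{2r}$.
By the choice of $D$,
\[
(1-|\hat f(a)|)^{2r}m(D)\le m(D\setminus\{a\})\le e^{-1/k}m(D).
\]
Hence $|\hat f(a)|\ge1/(4rk)\ge1/(4k^2)$.

A homomorphism $D\to G$ is a tuple of homomorphisms $D\to\Z_{N_j}$, one for each $j\le n$.
Given a homomorphism $\psi:D\to\Z_{N_j}$, let
\[
f_\psi=\sum_{a\in D}e^{2\pi\mathrm i\psi(a)/N_j}\hat f(a)\chi_a .
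\]
The moment $\int|f|^{2r}$ is the sum of $\prod_{i\le r}\hat f(a_i)\overline{\hat f(a_i')}$ over the solutions of $a_1+\cdots+a_r=a_1'+\cdots+a_r'$.
As $2r\le w+2$, passing to $f_\psi$ changes none of these terms, so $f_\psi$ is also a maximizer.
Distinct maps $\psi$ give functions at distance at least $2\sin(\pi/N_j)/(4k^2)\ge1/(k^2N_j)$.
By Claim~\ref{claim:max},
\[
\frac{\Gamma|D|}L\le\rho(D)\le C\frac{r|D|}\Theta\sum_{j=1}^n\log(2k^3N_j)\le C\frac{r|D|}{\Theta}\Gamma,
\]
and so $\Theta\le CrL$.
\end{proof}

The following claim splits an arbitrary support, at every scale, into a structured part and a part with small moments.
Let $J=\lceil\log_2k\rceil$.

\begin{claim}\label{claim:chain}
For every $S\subseteq G$ with $1\le|S|\le k$ there are sets $S=B_0\supseteq B_1\supseteq\cdots\supseteq B_J=\emptyset$ such that
\begin{equation}\label{eq:budget}
\sum_{j=0}^J2^j\rho(B_j)\le2k\Gamma,\qquad\sum_{j=0}^J2^j\dim B_j\le6k\ell,
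\end{equation}
and $\|u\|_S\le C2^{j/2}\|u\|_2$ for every $j$ and every $u\in H_{S\setminus B_j}$.
\end{claim}

\begin{proof}
For $i=1,2,\ldots$, let $I_i$ be a largest independent subset of $S\setminus(I_1\cup\cdots\cup I_{i-1})$, possibly empty.
The sizes $|I_i|$ are non-increasing and sum to at most $k$.
Put $t_j=\lfloor2^j/\ell\rfloor$ and $S_j=S\setminus(I_1\cup\cdots\cup I_{t_j})$, so that $S_0=S$ and $\dim S_j=|I_{t_j+1}|$.
The indices with $2^j<\ell$ contribute at most $2k\ell$ to $\sum_j2^j\dim S_j$.
For the others, $2^j\le2\ell t_j\le4\ell(t_j-t_{j-1})$, so $2^j\dim S_j\le4\ell\sum_{t_{j-1}<i\le t_j}|I_i|$.
Thus $\sum_j2^j\dim S_j\le6k\ell$.

Set $B_J=\emptyset$.
For $j=J-1,\ldots,0$, let $B_j$ be a largest set with
\[
B_{j+1}\subseteq B_j\subseteq S_j\qquad\text{and}\qquad\rho(B_j)\le\rho(B_{j+1})+2^{-j}\Gamma|B_j\setminus B_{j+1}| .
\]
The set $B_{j+1}$ always qualifies.
For $j=0$ the set $S$ qualifies, since $\Gamma\ge\log N$, so $B_0=S$.
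We have $\rho(B_j)\le\Gamma\sum_{i\ge j}2^{-i}|B_i\setminus B_{i+1}|$ and $\dim B_j\le\dim S_j$, and~\eqref{eq:budget} follows.

It remains to bound $\|u\|_S$.
For $j=J$ we use $\|u\|_S\le\|u\|_\infty\le\sqrt k\|u\|_2$.
Fix $j<J$, let $L=2^j$, and partition $S$ into
\[
B=B_j,\qquad U=S_j\setminus B_j,\qquad R=S\setminus S_j .
\]
By the triangle inequality it suffices to treat unit functions in $H_R$ and in $H_U$.

The set $R$ is a union of $t_j$ independent sets.
For unit $u\in H_R$, Claim~\ref{claim:rudin} and Cauchy--Schwarz give $\|u\|_{2\ell}\le2\sqrt{\ell t_j}\le2\sqrt L$.
For unit $g\in H_S$, the function $|g|^2$ is a density bounded by $k\le e^\ell$. So for $r\le\ell$,
\begin{equation}\label{eq:Rpart}
\Bigl(\int|g|^2|u|^{2r}\Bigr)^{1/(2r)}\le\Bigl(\int|g|^2|u|^{2\ell}\Bigr)^{1/(2\ell)}\le4\sqrt L ,
\end{equation}
as required.

Now suppose $U\neq\emptyset$. By the maximality of $B$,
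\begin{equation}\label{eq:maximal}
\rho(B\cup D)\ge\rho(B)+\Gamma|D|/L\qquad\text{for all }D\subseteq U .
\end{equation}
Let $I$ be maximal under inclusion among the subsets of $D$ that are independent over $B$.
Every element of $D\setminus I$ is a signed sum of at most $w+1$ elements of $I\cup B$, so a homomorphism on $B\cup D$ is determined by its values on $B$ and $I$.
Hence $\rho(B\cup D)\le\rho(B)+|I|\log N$, and~\eqref{eq:maximal} gives $|I|\ge|D|/L$.

Let $g$ be a unit function in $H_B$ or the constant $1$, and let $r\le w/2$.
Let $F$ be in the unit ball of the dual of $L^{2r}$ for the density $|g|^2$, and put $c_a=\int|g|^2\chi_aF$.
Go through $U$ in decreasing order of $|c_a|$, and build greedily a set $I$ independent over $B$.
By the previous paragraph, $I$ contains at least a $1/L$ fraction of every initial segment.
Summation by parts and the dual form of Claim~\ref{claim:rudin} give $\sum_{a\in U}|c_a|^2\le L\sum_{a\in I}|c_a|^2\le4rL$.
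Since $F$ was arbitrary,
\begin{equation}\label{eq:Bpart}
\int|g|^2|u|^{2r}\le(4rL)^r\qquad\text{for all unit }u\in H_U .
\end{equation}

As $2(\ell+1)\le w/2$, the case $g=1$ of~\eqref{eq:Bpart} gives the first hypothesis of Claim~\ref{claim:moments}.
The second follows from~\eqref{eq:maximal} and the subadditivity of $\rho$.
So for $1\le r\le\ell$, every unit $v\in H_U$ has $\int|v|^{2r+2}\le(CrL)^r$.
Every unit $v\in H_R$ satisfies the same bound, by~\eqref{eq:Rpart} with $g=u=v$.
H\"older's inequality now gives $\int|g|^2|u|^{2r}\le(CrL)^r$ for unit $u\in H_U$ and unit $g$ in $H_U$ or $H_R$.
For unit $g\in H_B$ we have~\eqref{eq:Bpart}.
A general unit $g\in H_S$ satisfies $|g|^2\le3(|g_B|^2+|g_U|^2+|g_R|^2)$, where $g_B,g_U,g_R$ are its three parts.
Therefore $\|u\|_S\le C\sqrt L$.
\end{proof}

Next we show that a set with small $\rho$ and small dimension lies in a moderately sized set that has a short description.

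\begin{claim}\label{claim:containers}
There is a probability distribution $\pi$ on non-empty sets $X\subseteq G$ with $\log|X|\le C\ell^2$, such that every $B\subseteq G$ with $|B|\le k$ is contained in some $X$ with
\[
\log(1/\pi(X))\le\rho(B)+C\ell^4(1+\dim B).
\]
\end{claim}

\begin{proof}
Let $R=w(w+2)$, and call a vector in $\Z^d$ \emph{short} if its $\ell_1$ norm is at most $R$.
There are at most $(2d+1)^R$ short vectors.
A lattice $\mathcal L$ generated by short vectors is generated by at most $d(1+\log_2R)$ of them.
Indeed, a maximal linearly independent set of generators spans a sublattice of covolume at most $R^d$, the covolume of $\mathcal L$ is at least $1$, and each generator added from outside the current sublattice at least halves the index.
So for $d\le k$ there are at most $\exp(C\ell^4d)$ such lattices.
Let $Y(\mathcal L)$ be the set of $(a_1,\ldots,a_d)\in G^d$ with $\sum_im_ia_i=0$ for all $m\in\mathcal L$.

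To sample from $\pi$, choose $d\in\{0,\ldots,k\}$, then such a lattice $\mathcal L\subseteq\Z^d$, then $(a_1,\ldots,a_d)\in Y(\mathcal L)$, each uniformly.
Output $X=\{\sum_im_ia_i:m\in\Z^d,\ \|m\|_1\le w\}$, which has size at most $(2k+1)^w$.

Given $B$, let $\{a_1,\ldots,a_d\}$ be a largest independent subset.
Every $b\in B$ can be written as $\sum_im_i(b)a_i$ with $\|m(b)\|_1\le w$, and we take $m(a_i)$ to be the $i$th standard basis vector.
Let $\mathcal L$ be generated by all short $m$ with $\sum_im_ia_i=0$.
For every $(a_1',\ldots,a_d')\in Y(\mathcal L)$, the map $b\mapsto\sum_im_i(b)a_i'$ is a homomorphism on $B$, because a relation of length at most $w+2$ in $B$ expands into a short relation among the $a_i$.
Distinct tuples give distinct maps, so $|Y(\mathcal L)|\le e^{\rho(B)}$.
The procedure therefore picks $d$, $\mathcal L$ and $(a_1,\ldots,a_d)$ with probability at least $(k+1)^{-1}\exp(-C\ell^4d-\rho(B))$, and in that case $X\supseteq B$.
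\end{proof}

We now turn to the sample.
The norm $\|\cdot\|_S$ only involves moments of order up to $2\ell$, and the next claim controls the values that are too rare for these moments to detect.

\begin{claim}\label{claim:large}
With probability at least $1-1/(2N)$, every $f:G\to\C$ satisfies
\[
\sum_{i=1}^q\bigl(|f(x_i)|-6\|f\|_{2\ell}\bigr)_+^2\le C\|\hat f\|_1^2\log N .
\]
\end{claim}

\begin{proof}
By scaling and by separating real and imaginary parts, it is enough to treat real $f$ with $\|\hat f\|_1=1/2$, with $e$ in place of $6$.
Let $\Omega$ be the list of the $4N$ functions $\pm\Re\chi_a$ and $\pm\Im\chi_a$, and write $f_\nu$ for the mean of a distribution $\nu$ on $\Omega$.
For $\tau\in\{1/q,2/q,\ldots,1\}$, let $\mathcal K_\tau=\{\nu:\|f_\nu\|_{2\ell}\le\tau\}$.
This set is closed and convex, and it contains the uniform distribution $\nu_0$.

A \emph{record} of length $t$ consists of $\tau$ and of pairs $(i_j,\eta_j)$ for $0\le j<t$, where $i_j\in\{1,\ldots,q\}$ and $\eta_j\in[-2,2]$ is a multiple of $1/q$.
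It defines distributions $\nu_1,\ldots,\nu_t$ as follows.
Let $\nu_j'(\omega)$ be proportional to $\nu_j(\omega)\exp(\eta_j\omega(x_{i_j}))$, and let $\nu_{j+1}$ minimize $\KL(\cdot\|\nu_j')$ on $\mathcal K_\tau$.
All of these have full support, by~\eqref{eq:pyth} with $\nu=\nu_0$.

For a fixed record, $\nu_t$ depends only on the at most $t$ sample points that the record names.
Given those, each other sample point satisfies $|f_{\nu_t}(x_i)|>e\tau$ independently, with probability at most $e^{-2\ell}\le q^{-10}$.
Let $b=\lceil\log N\rceil$.
The probability that at least $t+b$ of them do so is at most $q^{-9(t+b)}$.
There are at most $q(5q^2)^t\le q^{1+5t}$ records of length $t$, and $\sum_{t\ge0}q^{1+5t-9(t+b)}\le1/(2N)$.
So with probability at least $1-1/(2N)$, every record of every length $t$ satisfies
\begin{equation}\label{eq:record}
\bigl|\{i:|f_{\nu_t}(x_i)|>e\tau\}\bigr|\le2t+b .
\end{equation}

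Assume this, and let $f$ be real with $\|\hat f\|_1=1/2$.
Take $\tau=\lceil q\|f\|_{2\ell}\rceil/q$.
Then $f=f_\nu$ for some $\nu\in\mathcal K_\tau$.
Build a record by letting $i_t$ maximize $|f(x_i)-f_{\nu_t}(x_i)|$, and letting $\eta_t$ be $f(x_{i_t})-f_{\nu_t}(x_{i_t})$ rounded toward zero to a multiple of $1/q$.
By~\eqref{eq:pyth} and Hoeffding's lemma,
\[
\KL(\nu\|\nu_{t+1})-\KL(\nu\|\nu_t)\le-\eta_t\bigl(f(x_{i_t})-f_{\nu_t}(x_{i_t})\bigr)+\eta_t^2/2\le-\eta_t^2/2 .
\]
Hence $\sum_t\eta_t^2\le2\log(4N)$.
Let $y_1\ge\cdots\ge y_q$ be the numbers $(|f(x_i)|-e\|f\|_{2\ell})_+$ in decreasing order.
They are at most $1$, and~\eqref{eq:record} gives $y_i\le|\eta_t|+4/q$ whenever $i>2t+b$. Thus
\[
\sum_iy_i^2\le b+2\sum_{t<q}(|\eta_t|+4/q)^2\le C\log N .\qedhere
\]
\end{proof}

The last claim is a deviation bound for a single product.

\begin{claim}\label{claim:product}
Let $y,z:G\to\R$ and $b>0$ satisfy $\int y^2e^{z^2/b^2}\le40$.
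For every $E>0$, with probability at least $1-2e^{-E}$,
\[
\Bigl|\int_Qyz-\int yz\Bigr|\le b\sqrt{E/q}\,\Bigl(21+\int_Qy^2\Bigr).
\]
\end{claim}

\begin{proof}
For real $u$ and $v\ge0$ we have $e^{u-v}\le1+u+\frac12u^2e^{(u-v)_+}$.
This is clear for $u\le0$, and for $u>0$ it follows from Taylor's formula at the point $(u-v)_+\in[0,u]$.
Take $u=\lambda yz$ and $v=\lambda^2b^2y^2$, so that $u-v\le z^2/(4b^2)$.
Since $te^{t/4}\le e^t$, we get
\[
\int\exp(\lambda yz-\lambda^2b^2y^2)\le1+\lambda\int yz+20\lambda^2b^2\le\exp\Bigl(\lambda\int yz+20\lambda^2b^2\Bigr).
\]
Multiply over the $q$ independent points and apply Markov's inequality with $\lambda=\pm b^{-1}\sqrt{E/q}$.
\end{proof}

We can now combine the claims.

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Let $\delta_-$ be the largest power of two that is at most $1/q$, and let $\delta_+$ be the smallest that is at least $\sqrt{2k}$.
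Below, $\delta$ ranges over the set $\mathcal D$ of powers of two in $[\delta_-,\delta_+]$, which has at most $C\ell$ elements.
Let $t_\delta=\lceil64k\ell/\delta^2\rceil$, and let $C_1$ be a universal constant to be fixed later.

\smallskip\noindent\emph{The good event.}
A \emph{$\delta$-description} consists of a set $X$ in the support of the distribution $\pi$ of Claim~\ref{claim:containers}, together with a list $\omega_1,\ldots,\omega_{t_\delta}$ of functions from $\{\pm\chi_a,\pm\mathrm i\chi_a:a\in X\}$.
Its \emph{cost} is $\log(1/\pi(X))+t_\delta\log(4|X|)$, so the sum of $e^{-\mathrm{cost}}$ over all $\delta$-descriptions is at most $1$.
It defines the functions
\[
\tilde F_\delta=\frac{2\sqrt k}{t_\delta}\sum_j\omega_j,\qquad g_\delta=(|\tilde F_\delta|-\delta)_+\le2\sqrt k .
\]
Given $\delta<\delta_+$, a $\delta$-description and a $2\delta$-description, let $y_\delta=g_\delta+g_{2\delta}$.
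Let $z_\delta$ be $g_\delta-g_{2\delta}$ clipped to the interval $[-C_1\delta\sqrt\ell,C_1\delta\sqrt\ell]$.
Let $E_\delta$ be $\log(4N|\mathcal D|)$ plus the two costs.
By Claim~\ref{claim:product} and a union bound, the following holds with probability at least $1-1/(2N)$.
For every $\delta<\delta_+$ and every pair of descriptions with
\begin{equation}\label{eq:admissible}
\int y_\delta^2\exp\bigl(z_\delta^2/(C_1\delta)^2\bigr)\le40,
\end{equation}
we have
\begin{equation}\label{eq:deviation}
\Bigl|\int_Qy_\delta z_\delta-\int y_\delta z_\delta\Bigr|\le C_1\delta\sqrt{E_\delta/q}\,\Bigl(21+\int_Qy_\delta^2\Bigr).
\end{equation}
Fix a sample $Q$ for which this and the conclusion of Claim~\ref{claim:large} hold.
Let $\Phi\in[1,k]$ be the maximum of $\int_Q|g|^2$ over $k$-sparse unit functions $g$.
Let $f$ be a unit function in $H_S$ with $|S|\le k$. We will show that
\begin{equation}\label{eq:goal}
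\Bigl|\int_Q|f|^2-1\Bigr|\le C\Phi\sqrt{T/q}.
\end{equation}

\smallskip\noindent\emph{Choosing the descriptions.}
Take $B_0,\ldots,B_J$ from Claim~\ref{claim:chain} and $X_j\supseteq B_j$ from Claim~\ref{claim:containers}, and put $\kappa_j=\log(1/\pi(X_j))$.
By~\eqref{eq:budget}, $\sum_j2^j\kappa_j\le CT$.
For $j<J$, let $f_j$ be the part of $f$ on $B_j\setminus B_{j+1}$, and let $\sigma_j=\sum_{i\le j}2^{i/2}\|f_i\|_2$.
Since $\sum_j\|f_j\|_2^2=1$, Cauchy--Schwarz gives $\sigma_j\le\sqrt{2k}$, and Young's convolution inequality gives $\sum_j2^{-j}\sigma_j^2\le C$.

Let $j(\delta)$ be the least $j<J$ with $\sigma_j>\delta$, or $J$ if there is none.
Let $F_\delta$ be the part of $f$ on $B_{j(\delta)}$.
Then $F_{\delta_+}=0$.
Applying Claim~\ref{claim:chain} to each term of $f-F_\delta=\sum_{i<j(\delta)}f_i$ gives
\begin{equation}\label{eq:approx}
\|f-F_\delta\|_S\le C\delta .
\end{equation}
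Summing geometric series and using Cauchy--Schwarz,
\begin{equation}\label{eq:kappa}
\sum_\delta\delta\sqrt{\kappa_{j(\delta)}}\le2\sum_{j<J}\sigma_j\sqrt{\kappa_j}+2\delta_+\sqrt{\kappa_J}\le C\Bigl(\sum_{j\le J}2^j\kappa_j\Bigr)^{1/2}\le C\sqrt T .
\end{equation}

The function $F_\delta/(2\sqrt k)$ is the mean of a distribution on $\{\pm\chi_a,\pm\mathrm i\chi_a:a\in X_{j(\delta)}\}$.
Draw $\omega_1,\ldots,\omega_{t_\delta}$ independently from it, and let $\mathcal B_\delta$ be the set where $|\tilde F_\delta-F_\delta|>\delta$.
By Hoeffding's inequality, each $x$ lies in $\mathcal B_\delta$ with probability at most $4e^{-4\ell}$.
Since $4e^{-4\ell}(q+e^{3\ell})<1$, there is an outcome for which $\mathcal B_\delta$ contains no sample point and has measure at most $e^{-3\ell}$.
Fix this $\delta$-description. Then
\begin{equation}\label{eq:sandwich}
|F_\delta|-2\delta\le g_\delta\le|F_\delta|\qquad\text{outside }\mathcal B_\delta .
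\end{equation}
In particular, $\int_Qy_\delta^2\le4\Phi$.
These descriptions have $E_\delta\le C(\log N+\kappa_{j(\delta)}+\kappa_{j(2\delta)}+k\ell^3/\delta^2)$, so~\eqref{eq:kappa} gives
\begin{equation}\label{eq:total}
\sum_{\delta<\delta_+}\delta\sqrt{E_\delta}\le C\bigl(\sqrt{k\log N}+\sqrt T+\ell\sqrt{k\ell^3}\bigr)\le C\sqrt T .
\end{equation}

\smallskip\noindent\emph{Checking~\eqref{eq:admissible}.}
For $\delta<\delta_+$, let $\Delta_\delta=F_\delta-F_{2\delta}$.
By~\eqref{eq:approx}, whose constant does not involve $C_1$, we can fix $C_1$ so that
\begin{equation}\label{eq:C1}
6\|\Delta_\delta\|_S+8\delta\le C_1\delta .
\end{equation}
Let $\mathcal G$ be the complement of $\mathcal B_\delta\cup\mathcal B_{2\delta}$.
On $\mathcal G$, the bounds~\eqref{eq:sandwich} give
\begin{equation}\label{eq:onG}
y_\delta^2\le2|F_\delta|^2+2|F_{2\delta}|^2,\qquad|g_\delta-g_{2\delta}|\le|\Delta_\delta|+4\delta .
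\end{equation}
The functions $F_\delta$ and $F_{2\delta}$ lie in the unit ball of $H_S$, and $\||\Delta_\delta|+4\delta\|_S\le C_1\delta/2$.
By the definition of $\|\cdot\|_S$ and Markov's inequality,
\begin{equation}\label{eq:tail}
\int\one_{\mathcal G}\,y_\delta^2\,\one\bigl[|g_\delta-g_{2\delta}|\ge C_1\delta\sqrt r\bigr]\le4\cdot4^{-r}\qquad\text{for }r=0,1,\ldots,\ell .
\end{equation}
So $\mathcal G$ contributes at most $\sum_{r\ge0}4^{1-r}e^{r+1}<35$ to the integral in~\eqref{eq:admissible}.
Its complement contributes at most $2e^{-3\ell}\cdot16k\cdot e^\ell\le1$.
Hence~\eqref{eq:deviation} applies, and with~\eqref{eq:total} it gives
\begin{equation}\label{eq:main}
\sum_{\delta<\delta_+}\Bigl|\int_Qy_\delta z_\delta-\int y_\delta z_\delta\Bigr|\le C\Phi\sqrt{T/q}.
\end{equation}

\smallskip\noindent\emph{The remaining errors.}
The error caused by clipping is
\[
e_\delta=|g_\delta^2-g_{2\delta}^2-y_\delta z_\delta|=y_\delta\bigl(|g_\delta-g_{2\delta}|-C_1\delta\sqrt\ell\bigr)_+\le y_\delta^2 .
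\]
By~\eqref{eq:tail} with $r=\ell$, we have $\int e_\delta\le4^{1-\ell}+32ke^{-3\ell}$, and so $\sum_\delta\int e_\delta\le C/q$.
At the sample points,~\eqref{eq:onG},~\eqref{eq:C1} and $\|\Delta_\delta\|_{2\ell}\le\sqrt\ell\|\Delta_\delta\|_S$ give $e_\delta\le y_\delta(|\Delta_\delta|-6\|\Delta_\delta\|_{2\ell})_+$.
The functions $\Delta_\delta$ are parts of $f$ on disjoint sets, so $\sum_\delta\|\hat\Delta_\delta\|_1\le\sqrt k$.
By Cauchy--Schwarz and Claim~\ref{claim:large},
\[
\sum_{\delta<\delta_+}\int_Qe_\delta\le C\sqrt{\frac{\Phi\log N}q}\sum_{\delta<\delta_+}\|\hat\Delta_\delta\|_1\le C\sqrt{\Phi T/q}.
\]
The sum of $g_\delta^2-g_{2\delta}^2$ over $\delta<\delta_+$ telescopes to $\Psi=g_{\delta_-}^2-g_{\delta_+}^2$.
Combining these error bounds with~\eqref{eq:main}, we obtain $|\int_Q\Psi-\int\Psi|\le C\Phi\sqrt{T/q}$.

Finally,~\eqref{eq:approx} gives $\|f-F_{\delta_-}\|_\infty\le\sqrt k\|f-F_{\delta_-}\|_2\le C\sqrt k/q$, and $F_{\delta_+}=0$.
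By~\eqref{eq:sandwich}, $|\Psi-|f|^2|\le Ck/q$ outside $\mathcal B_{\delta_-}\cup\mathcal B_{\delta_+}$.
On that set the difference is at most $Ck$, and the set avoids the sample and has measure at most $2e^{-3\ell}$.
Since $k/q\le\sqrt{T/q}$, this proves~\eqref{eq:goal}.

Let $C_0$ be twice the constant in~\eqref{eq:goal}.
If $q\ge C_0^2T$, then maximizing over $f$ gives $\Phi\le1+\Phi/2$.
So $\Phi\le2$, and~\eqref{eq:goal} is the required bound.
\end{proof}

\begin{remark}\label{rem:open}
The term $\log^5(k/\eps)$ in Theorem~\ref{thm:upper} comes from describing the lattices in Claim~\ref{claim:containers} and the lists $\omega_1,\ldots,\omega_{t_\delta}$, and we have not optimized its exponent.
For $G=\Z_N$ and fixed $\eps$, the theorem improves on~\cite{BIK26} when $k\to\infty$ and $\log k=o((\log N)^{1/4})$.
When $k$ is a fixed power of $N$, the sets $X$ may be all of $G$ and the method gives nothing new.
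In that case the number of rows needed for the discrete Fourier transform is still only known to lie between the orders $k\log N$ and $k\log^2N$.
\end{remark}

\end{document}
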